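\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\D}{\mathsf D}
\newcommand{\A}{\mathsf A}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\rr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title{\textbf{Bounded Diameter Through Bubble-Sheet Singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

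\begin{abstract}
We prove the bounded diameter conjecture for the mean curvature flow of closed mean convex hypersurfaces in $\R^4$, and of closed three-convex hypersurfaces in every dimension. The bound holds up to the first singular time and, for each component, at all later regular times. More generally, it holds whenever the singularities are spherical, of neck type or of bubble-sheet type, with conical singularities allowed at the final time. The earlier diameter bounds of Gianniotis-Haslhofer, Du and Huang-Jiang come with an $L^{n-1}$ curvature bound, which is false in the presence of bubble-sheets. We show that this bound survives away from the points where the hypersurface looks like $\R^2\times S^{n-2}$. The main new tool is a holomorphic function that predicts, up to an exponentially small error, where a bubble-sheet will have vanished.
\end{abstract}

\tableofcontents

\section{Introduction}
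Let $\{M_t\}_{t\in[0,T)}$ be a mean curvature flow of closed connected embedded hypersurfaces in $\R^{n+1}$, where $T$ is the first time at which the curvature blows up. The flow stays in a fixed ball, but the distance $d_t$ measured along $M_t$ can increase. One would like to know that the hypersurface cannot coil up as it becomes singular.

\begin{conjecture}[{bounded diameter conjecture, \cite[Conj 1.1]{Du}}]\label{conj}
$\sup_{t<T}\diam(M_t,d_t)<\infty$.
\end{conjecture}

By Topping's inequality \cite{Top}, the conjecture follows from a bound for $\int_{M_t}|A|^{n-1}$. The known results establish both bounds.

\begin{theorem}[Gianniotis-Haslhofer \cite{GH}, Du \cite{Du}, Huang-Jiang \cite{HJ}]
The diameter and $\int_{M_t}|A|^{n-1}$ stay bounded if $M_0$ is two-convex, or if all singularities at time $T$ are of neck or conical type, or if $n=2$.
\end{theorem}

In each of these cases the region of high curvature is essentially one-dimensional. This is no longer so at a \emph{bubble-sheet} singularity, modeled on $\R^2\times S^{n-2}$. A thin tube around a two-sphere shows that the curvature bound then fails \cite{GH,Du}. The conjecture has therefore remained open even for mean convex hypersurfaces in $\R^4$. Generic mean convex flows have only nondegenerate singularities \cite{DHS}, but no such information is available for a given flow.

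The new difficulty is easy to picture. Near a bubble-sheet singularity, $M_t$ is a thin sphere bundle over a planar domain, closed up along the boundary of that domain. The Lojasiewicz inequality of Colding-Minicozzi \cite{CM15} shows that the domain is nearly flat, but says nothing about its shape. A priori it could erode into an ever longer spiral or maze.

\subsection{Main results}
We work with a unit-regular integral Brakke flow $\M$ starting at a closed smoothly embedded hypersurface, and write $M_t$ for its support at time $t$. Every smooth closed embedded flow extends to such a flow \cite{Ilm,Whi05}. A time is \emph{regular} if it carries no singular point. Put $\mathcal C^k=\R^k\times S^{n-k}(\sqrt{2(n-k)})$ for $0\le k<n$. A singular point is \emph{$k$-cylindrical}, \emph{conical} or \emph{compact} if it has a multiplicity one tangent flow generated by a rotation of $\mathcal C^k$, by a smooth asymptotically conical shrinker, or by a smooth compact shrinker, respectively.

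\begin{theorem}[diameter bound]\label{main}
Let $T<\infty$. Suppose that every singular point of $\M$ at a time $t\le T$ is $k$-cylindrical with $k\le2$, except that conical and compact singularities are also allowed at time $T$. Then there is $C<\infty$ such that, at every regular time $t<T$, every component of $M_t$ has intrinsic diameter at most $C$.
\end{theorem}

In $\R^4$ all cylinders have $k\le 2$, so the theorem covers every flow there whose singularities are of the generic types. Recall that a hypersurface is three-convex if the sum of its three smallest principal curvatures is positive. For $n=3$ this is mean convexity. Three-convex flows become extinct in finite time and have only $k$-cylindrical singularities with $k\le2$ \cite{Whi03,HK}, and almost every time is regular for them \cite{CM16}. Hence we obtain:

\begin{corollary}[mean convex flows in $\R^4$ and three-convex flows]
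Conjecture \ref{conj} holds for all mean convex hypersurfaces in $\R^4$ and all three-convex hypersurfaces in $\R^{n+1}$. Moreover, the components of the level set flow have uniformly bounded intrinsic diameter at all regular times up to extinction.
\end{corollary}

We also locate the failure of the curvature bound. A hypersurface is \emph{$\delta$-close} to a model if in $B(0,1/\delta)$ it is a multiplicity one normal graph over a rotation of the model, with $C^{[1/\delta]}$ norm less than $\delta$.

\begin{definition}[sheet points and edge]
Fix $\delta_0>0$. A point $x\in M_t$ is a \emph{sheet point of radius $\rho$} if $\sqrt{2(n-2)}\,\rho^{-1}(M_t-\hat x)$ is $\delta_0$-close to $\mathcal C^2$ for some $\hat x\in B(x,2\rho)$. The \emph{edge} $E_t$ consists of all other points of $M_t$. For $n=2$ we set $E_t=M_t$.
\end{definition}

\begin{theorem}[curvature bound]\label{cb}
In the setting of Theorem \ref{main}, for every $\delta_0>0$ the integral $\int_{E_t}|A|^{n-1}d\mu$ is bounded uniformly over regular times $t<T$.
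\end{theorem}

Our constants depend on certain orders of vanishing at the singular points, and we do not bound them in terms of the geometry of $M_0$. Cylinders with $k\ge3$ are not covered, so Conjecture \ref{conj} remains open in general.

\subsection{Ideas and key ingredients}
We show that the edge has bounded length in a multi-scale sense. A planar separation argument then bounds the diameter.

The shape of the edge is governed by small variations in the thickness of the sheet. At a degenerate singularity these may be far smaller than the bending of the axis or the eccentricity of the cross-sections. To isolate them, we describe the cross-sections by support functions and complexify the two axis variables. We then run a Lyapunov-Perron iteration for a large but finite number of steps. This gives a holomorphic function $G$, the \emph{defect}. Up to an exponentially small error, $G$ vanishes if the sheet collapses all at once, and from one scale to the next it is simply multiplied by a constant, with a small relative error.

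Holomorphy leads to a dichotomy. If $G$ is exponentially small near the singular point at all scales, smallness propagates outward, a whole disc collapses at once, and there is no edge. Otherwise $G$ satisfies a doubling estimate, uniformly at all nearby points and scales. Then, at all but boundedly many scales, the edge lies near the zero lines of a homogeneous polynomial, and it avoids a cone whose direction changes only boundedly many times. This gives the length bound. We use the analyticity of the equation throughout. In merely smooth ambient metrics the singular set can be an arbitrary closed subset of the axis \cite{Tsi}.

Several techniques are borrowed. The complex extension uses Angenent's parameter trick \cite{Ang}. Truncating a divergent iteration on shrinking complex domains is familiar from averaging theory \cite{Nei}. The matrix Riccati equation for the neutral modes appears in \cite{DH,SX,BLa}, and the control of graphical radii in Section \ref{fine} is in the spirit of \cite{CM15,BLa}. A different unique continuation question at cylinders is studied in \cite{HZ}. The covering argument is related to the neck decompositions in \cite{FL,HJ} and to the cone conditions in \cite{MO}.

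\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{pre} collects known results and two consequences.
\item Section \ref{tubes} extends nearly cylindrical flows to complex values of the axis variables.
\item Section \ref{defect} constructs the defect and gives a criterion for sheet points.
\item Section \ref{fine} follows the unstable and neutral modes through the scales.
\item Section \ref{uc} proves the dichotomy.
\item Section \ref{edge} bounds the length of the edge.
\item Section \ref{completion} proves Theorems \ref{main} and \ref{cb}.
\end{itemize}

\section{Preliminaries}\label{pre}
Decreasing $\delta_0$ enlarges $E_t$, so we assume that $\delta_0$ is small. We fix a H\"older exponent $\alpha\in(0,1)$. Constants $C,c$ are dimensional unless the context indicates otherwise. A space-time point $X=(x,t)$ is \emph{$(k,\delta)$-cylindrical at scale $r$} if $r^{-1}(M_{t-r^2}-x)$ is $\delta$-close to $\mathcal C^k$.

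\begin{theorem}[{small axis tilt, \cite[Sec 1.3]{BLa}, after \cite{CM15,GH}}]\label{tilt}
For every $\eps>0$ there is $\delta>0$ such that, if $X$ is $(k,\delta)$-cylindrical at two scales, then it is $(k,\eps)$-cylindrical at all scales between them, with one fixed axis.
\end{theorem}

\begin{theorem}[{blowup limits, \cite[Sec 1.3]{BLb}}]\label{blowup}
Let $X_*$ be $k$-cylindrical. Every limit of rescalings of $\M$ about points $X_i\to X_*$, at scales $r_i\to0$, is empty, or a multiplicity one hyperplane, or an ancient flow whose tangent flow at $-\infty$ is a multiplicity one $k'$-cylinder with $k'\le k$.
\end{theorem}

We use two further standard facts. \emph{Avoidance} of shrinking spheres shows that $M_{t'}$ lies within distance $\sqrt{2n(t'-t)}$ of $M_t$ for $t'>t$. \emph{Pseudolocality} \cite{INS,EH}, with Schauder estimates, shows the following. If $M_{-1}$ is sufficiently $C^{2,\alpha}$-close to $\mathcal C^k$ in a sufficiently large ball, then on a given compact subset of $\R^{n+1}\times[-1,0)$ the flow is as close as we like to the shrinking cylinder. This holds in the parabolic $C^{2,\alpha}$ norm, and in higher norms away from $t=-1$. The same is true for hyperplanes, including at time $0$.

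\begin{lemma}[few bad scales, cf.\ \cite{CHN}]\label{few}
Let $X_*$ be $k$-cylindrical, let $\delta,r_0>0$, and put $r_j=e^{-j/2}r_0$. There is $C<\infty$ such that, for all $X\in\M$ near $X_*$ and all but $C$ indices $j\ge0$, the slice $r_j^{-1}(M_{t-r_j^2}-x)$ is $\delta$-close to a hyperplane or to some $\mathcal C^{k'}$ with $k'\le k$.
\end{lemma}
\begin{proof}
Otherwise Huisken's monotonicity formula \cite{Hui90} gives points $X_i\to X_*$ and bad scales tending to zero, around which the Gaussian density ratio is nearly constant over a longer and longer range. The rescalings converge to a nonempty backward selfsimilar flow. By Theorem \ref{blowup} it is one of the listed models, and the convergence is smooth by \cite{Whi05}. This is a contradiction.
\end{proof}

\begin{lemma}[confinement]\label{conf}
Let $X_*=(p,t_*)$ be $2$-cylindrical, with axis the $y$-plane in coordinates $(y,z)\in\R^2\times\R^{n-1}$. There are a dimensional $\delta>0$ and a ball $\mathcal V$ around $p$ with the following property. If $X=(x,t)$ is near $X_*$ and is $(2,\delta)$-cylindrical at a small scale $r$, then its axis makes an angle less than $\frac1{100}$ with the $y$-plane, and
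\[
|z(x')-z(x)|\le\tfrac1{10}|y(x')-y(x)|+Cr\qquad\text{for } x'\in M_{t'}\cap\mathcal V,\quad |t'-t|\le r^2 .
\]
\end{lemma}
\begin{proof}
Choose the radius of $\mathcal V$ so that $X_*$, and hence every nearby $X$, is very nearly cylindrical at that scale. By Theorem \ref{tilt}, $X$ is nearly cylindrical at all scales between $r$ and this radius, with axis close to the $y$-plane. If $|x'-x|\ge Cr$, apply avoidance to the slice at scale $|x'-x|/C$.
\end{proof}

\begin{definition}[regularity scale]
For a regular time $t$ and $x\in M_t$, let $\rr(x)$ be the largest $r\le1$ such that $|A(x')|\le1/r$ and $d_t(x',x'')\le2|x'-x''|$ for all $x',x''\in M_t\cap B(x,r)$.
\end{definition}

The function $\rr$ is positive and $1$-Lipschitz. At a sheet point it is comparable to the radius, if the radius is at most $1$.

\section{Holomorphic tubes}\label{tubes}
In Sections \ref{tubes}--\ref{uc} we fix a $2$-cylindrical point $X_*$ and put $m=n-2$ and $S=S^m$. A \emph{frame} is an orthonormal basis of $\R^{n+1}$, giving coordinates $(y,z)\in\R^2\times\R^{m+1}$. Let $F_*$ be a frame whose $y$-plane is the axis at $X_*$. All frames used have their $y$-plane close to this axis.

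Working \emph{at scale $r$ around $X=(x,t)$} means translating and rescaling so that $X$ becomes the origin and the time $t-r^2$ becomes $-1$. We consider only the part of the flow in $\mathcal V$, over discs in the $y$-plane that are much smaller than $\mathcal V$. By Lemma \ref{conf}, nothing enters the region over such a disc through $\partial\mathcal V$.

If the slices $\{y=\mathrm{const}\}$ are strictly convex, with support functions $P(y,\theta,t)$, $\theta\in S$, then the hypersurface is parametrized by $(y,P\theta+\nabla_\theta P)$. Let indices $i,j$ denote $y$-derivatives, and put
\[
\mathcal R=\nabla^2_\theta P+Pg_S,\qquad a^{ij}=\delta_{ij}-\frac{P_iP_j}{1+P_lP_l}.
\]
With respect to the normal vector $(-\nabla_yP,\theta)$, the second fundamental form is block diagonal, with blocks $-P_{ij}$ and $\mathcal R$. The corresponding blocks of the inverse metric are $a^{ij}$ and $\mathcal R^{-2}+a^{ij}\mathcal R^{-1}\nabla_\theta P_i\otimes\mathcal R^{-1}\nabla_\theta P_j$. Hence mean curvature flow reads
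\begin{equation}\label{P}
P_t=a^{ij}P_{ij}-\tr\mathcal R^{-1}-a^{ij}\mathcal R^{-1}(\nabla_\theta P_i,\nabla_\theta P_j).
\end{equation}
Translating a slice just adds a first spherical harmonic to $P$. A curved axis therefore needs no reparametrization, and we can complexify $y$ while keeping $\theta$ real.

Let $\Pi_0,\Pi_1$ be the projections onto spherical harmonics of degree $0$ and $1$, and let $\Pi_-=1-\Pi_0-\Pi_1$. With $t=-e^{-\sigma}$ and $Z=\Pi_1P$, write
\[
P=Z+e^{-\sigma/2}(\sqrt{2m}+v),\quad Y=\nabla_yZ,\quad U=(Y,v),\quad \D=e^{-\sigma/2}\nabla_y,\quad W=Y+\D v.
\]
Then $W=\nabla_yP$, and \eqref{P} gives
\begin{equation}\label{sys}
Y_\sigma=\D\Pi_1\N(U),\qquad v_\sigma=Lv+(1-\Pi_1)\N(U),\qquad \N(U)=\D\cdot W+Q .
\end{equation}
Here $L=\frac1{2m}\Delta_\theta+1$ has eigenvalue $1$ on constants, and spectrum in $(-\infty,-1/m]$ on the range of $\Pi_-$. The term $Q$ is a holomorphic function of $(v,\nabla^2_\theta v,W,\nabla_\theta W,\D W)$ that vanishes to second order at zero. If $Y=0$ and $v$ is independent of $\theta$, then
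\begin{equation}\label{quad}
Q=-\frac{v^2}{2\sqrt{2m}}+\text{terms of order at least three}.
\end{equation}

The following norms are functions of $y$. At a fixed time, $|U|=|Y|+\|v\|_{C^{2,\alpha}(S)}$. For an interval $I$ of $\sigma$, let $[U]_I$ be the supremum, over unit subintervals $I'$, of the $C^{\alpha/2}(I')$ norm of $Y$ plus the parabolic $C^{2,\alpha}(S\times I')$ norm of $v$.

Let $\BB_r(y)$ denote a ball in $\mathbb C^2$, with $\BB_r=\BB_r(0)$. For a small dimensional constant $\kappa$, put
\[
D(R)=\{y+\zeta:\ y\in\R^2,\ |y|<R,\ \zeta\in\mathbb C^2,\ |\zeta|<\kappa(R-|y|)\}.
\]
This set is convex, $\BB_{\kappa R}\subset D(R)\subset\BB_R$, and $D(R-a)+\BB_{\kappa a}\subset D(R)$. We call $M_{-1}$ an \emph{$a$-tube over $\Omega\subset\mathbb C^2$} if the whole part of $M_{-1}$ over $\Omega\cap\R^2$ is given by a support function that extends holomorphically to $\Omega$ with $|U|\le a$.

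\begin{lemma}[holomorphic pseudolocality]\label{hol}
If $\kappa$ is small, then for every $\eps'>0$ the following hold.
\begin{enumerate}[(a)]
\item There are $\eps>0$ and $\ell<\infty$, independent of $R$, such that if $M_{-1}$ is an $\eps$-tube over $D(R)$, then for $\sigma\in[0,1]$ the flow is a tube over $D(R-\ell)$ with $[U]_{[0,1]}\le\eps'$.
\item For every $R$ there is $\delta>0$ such that if the origin is $(2,\delta)$-cylindrical at scale $\sqrt2$, with axis within angle $\delta$ of the $y$-plane, then $M_{-1}$ is an $\eps'$-tube over $D(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $Z_0$ be the value of $Z$ at $t=-1$. Put
\[
\phi=P-Z_0-\sqrt{2m|t|},\qquad \mathcal A=\Delta_y+\tfrac1{2m|t|}(\Delta_\theta+m).
\]
Then $(\partial_t-\mathcal A)\phi=\mathcal Q(\phi)$, where $\mathcal Q$ is $\Delta_yZ_0$ plus terms at least quadratic in $\nabla Z_0$, $\nabla^2Z_0$ and the spatial $2$-jet of $\phi$. Given $\eps''>0$, take $\ell$ large and then $\eps$ small. By pseudolocality and avoidance, $\phi$ describes the flow over the real disc $|y|\le R-\ell/4$ for $-1\le t\le-1/e$, and has parabolic $C^{2,\alpha}$ norm at most $\eps''$ there.

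Choose a smooth $d\ge0$ on $\R^2$, with dimensional bounds on its derivatives, such that
\[
R-\tfrac34\ell-|y|\le d(y)\le(R-\tfrac12\ell-|y|)_+ .
\]
Put $\Psi_\zeta(y)=y+d(y)\zeta$. Take cutoff functions $\chi_1,\chi$ supported in $|y|<R-\ell/4$, with $\chi_1=1$ on $|y|\le R-\ell/2$ and $\chi=1$ near the support of $\chi_1$. For real $|\zeta|<\kappa$, the function $\psi=(\chi\phi)\circ\Psi_\zeta$ solves
\begin{equation}\label{trick}
(\partial_t-\mathcal A)\psi=\mathcal E_\zeta\psi+\chi_1\mathcal Q_\zeta(\psi)+g\qquad\text{on }\R^2\times S .
\end{equation}
Here $\mathcal E_\zeta$ is the difference between the pullback of $\Delta_y$ and $\Delta_y$, so its coefficients are $O(\kappa)$, and $\mathcal Q_\zeta$ is the pullback of $\mathcal Q$. The term $g=(\partial_t-\mathcal A)(\chi\phi)-\chi_1\mathcal Q(\phi)$ vanishes on the support of $d$, is independent of $\zeta$, and is $O(\eps+\eps'')$.

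By hypothesis, the initial value and all terms of \eqref{trick} extend holomorphically to $\zeta\in\BB_\kappa$. If $\kappa$ and $\eps''$ are small, the Schauder estimate for $\partial_t-\mathcal A$ and the contraction principle give a unique small solution. It has norm $O(\eps+\eps'')$ and depends holomorphically on $\zeta$. For real $\zeta$ it is $(\chi\phi)\circ\Psi_\zeta$. Thus $\phi$ extends holomorphically, with this bound, to each ball $\BB_{\kappa d(y)}(y)$. The balls have real centers, so the extensions agree on overlaps. They cover $D(R-\frac34\ell)$, and Cauchy's estimates finish the proof.

(b) Argue in the same way on a larger disc, for $-2\le t\le-1$, with $Z_0=0$ and $\Psi_\zeta=y+(t+2)d(y)\zeta$. Now the initial value needs no extension. Equation \eqref{trick} acquires a first order term with coefficients bounded in terms of $R$. Subdividing the time interval absorbs this term, at the cost of a constant depending on $R$.
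\end{proof}

\begin{lemma}[propagation of smallness]\label{small}
There is $p_0\ge1$ such that the following holds for large $R$. Let $f$ be a holomorphic map from $D(R)$ to a Banach space, with $|f|\le1$ everywhere and $|f|\le\omega\le1$ on the real unit disc. Then
\begin{enumerate}[(a)]
\item $|f|\le\omega^{0.98-C/\log R}$ on $\BB_{R^{1/100}}$;
\item $|f|\le\omega^{c\,s^{p_0}/\log R}$ on $D((1-s)R)$, for $0<s<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the disc $|\xi|<\kappa R/2$ in $\mathbb C$, the segment $[-\frac12,\frac12]$ has harmonic measure at least $0.99-C/\log R$ at points with $|\xi|\le R^{1/100}$. The two-constants theorem in each variable gives (a). Hadamard's three circles theorem then gives $|f|\le\omega^{c/\log R}$ on $\BB_{\kappa R/2}$. If $\xi\in D(R)$ and $0\le u<1$, then $\BB_{\kappa(1-u)R}(u\xi)\subset D(R)$ by convexity. We reach $(1-s)\xi$ by a chain of $C\log(2/s)$ applications of the three circles theorem in such balls, each of which multiplies the exponent by a constant.
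\end{proof}

\section{The defect and a criterion for sheet points}\label{defect}
The only unstable direction in \eqref{sys} is $\Pi_0v$. We measure how far it is from the value that would keep $U$ small for all $\sigma\ge0$. Put
\[
\K f=\Big(\int_0^\sigma\D\Pi_1f\,d\sigma',\ \int_0^\sigma e^{(\sigma-\sigma')L}\Pi_-f\,d\sigma'-\int_\sigma^\infty e^{\sigma-\sigma'}\Pi_0f\,d\sigma'\Big).
\]
This solves \eqref{sys} with $f$ in place of $\N(U)$. Let $\K_0f$ be the solution of the same linear system on $[0,1]$ with zero initial value. Given the data $U(0)$, define on $[0,\infty)$
\[
\bar U^0=0,\qquad \bar U^{l+1}=\big(Y(0),\,e^{\sigma L}\Pi_-v(0)\big)+\K\N(\bar U^l).
\]
For $J\ge1$, the \emph{defect} is the function $G^J(y)$ determined by
\[
U(0)=\bar U^J(0)+(0,G^J).
\]
These expressions are local and holomorphic in $y$, real for real $y$, and compatible with parabolic rescaling. The iteration loses $y$-derivatives, so we do not claim that it converges.

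Suppose $U,U'$ are holomorphic on $\BB_h(y)$, where $h\ge1$, and $[U],[U']\le a$ with $a$ small. Cauchy's estimates and Schauder's estimates on $S$ give
\begin{equation}\label{lip}
[\K\N(U)-\K\N(U')](y)\le C(a+h^{-1})\sup_{\BB_h(y)}[U-U'],
\end{equation}
and likewise for $\K_0$. The constant is uniform on $[0,\infty)$ because of the spectral gap of $L$ and the integrable factor $e^{-\sigma/2}$ in $\D$.

We always take $h=J^2$ with $J$ large. Fix a dimensional $\eps'$ so small that the coefficient in \eqref{lip} is at most $\frac14$ for all functions that arise from data of size $\eps'$. Let $\eps_0\le\eps'$ and $\ell$ be the corresponding constants of Lemma \ref{hol}(a). Write $U_\perp=(Y,\Pi_-v)$. If $|U(0)|\le\eps'$ on $\BB_{J^3}(y)$, then induction on $l$ gives, at $y$,
\begin{equation}\label{picard}
[\bar U^J]\le C\sup_{\BB_{J^3}(y)}|U_\perp(0)|,\qquad [\bar U^J-\bar U^l]\le C4^{-l}\quad(l\le J).
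\end{equation}
In particular $|G^J-G^l|\le C4^{-l}$ for $1\le l\le J$.

\begin{proposition}[evolution of the defect]\label{step}
Let $M_{-1}$ be an $a$-tube over $D(R)$, with $a\le\eps_0$. Let $J$ be large and $J\le J'\le2J$. Write $\bar U=\bar U^J$ and $G=G^J$, and let $\bar U',G'$ be formed by $J'$ iterations from the data at $\sigma=1$. Then on $D(R-C_0J^3)$, with $C_0$ dimensional, we have $[U]_{[0,1]}\le Ca+4^{-J}$ and
\begin{equation}\label{key}
|G'-eG|+[\bar U'-\bar U]_{[1,\infty)}\le C(a+J^{-2})\,G^*+C4^{-J},
\end{equation}
where $G^*(y)=\max_{0\le l\le3J}2^{-l}\sup_{\BB_{lJ^2}(y)}|G|$.
\end{proposition}
\begin{proof}
We repeatedly use the following observation, each time giving up $CJ^3$ in the radius. If $w\le1$ and $w(y)\le g(y)+\frac14\sup_{\BB_h(y)}w$, then
\begin{equation}\label{iter}
w(y)\le\sum_{l<J}4^{-l}\sup_{\BB_{lh}(y)}g+4^{-J}.
\end{equation}
Lemma \ref{hol} gives $[U]_{[0,1]}\le\eps'$ on $D(R-\ell)$. Duhamel's formula, \eqref{lip} and \eqref{iter} improve this to $Ca+4^{-J}$.

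The difference $\Xi=U-\bar U$ has initial value $(0,G)$. Hence on $[0,1]$,
\[
\Xi-(0,e^\sigma G)=\K_0\N(U)-\K_0\N(\bar U^{J-1}).
\]
By \eqref{lip} and \eqref{picard}, the right side has norm at most $\eta\sup_{\BB_h(y)}[\Xi]+C4^{-J}$, where $\eta\le\min\{\frac14,C(a+J^{-2})\}$. Applying \eqref{iter} to $[\Xi]$ and substituting back gives
\begin{equation}\label{Xi}
[\Xi-(0,e^\sigma G)]_{[0,1]}(y)\le C\eta\sum_{l\le J}4^{-l}\sup_{\BB_{lh}(y)}|G|+C4^{-J}.
\end{equation}

On $[1,\infty)$, both $\bar U$ and $\bar U'$ satisfy the fixed point equation of the iteration started at $\sigma=1$, up to errors $C4^{-J}$. Their data are $\bar U_\perp(1)$ and $U_\perp(1)$. Therefore
\[
[\bar U'-\bar U](y)\le C|\Xi_\perp(1)|(y)+\tfrac14\sup_{\BB_h(y)}[\bar U'-\bar U]+C4^{-J}.
\]
Now \eqref{iter} and \eqref{Xi} bound $[\bar U'-\bar U]$ as claimed. Finally, $(0,G')=\Xi(1)+\bar U(1)-\bar U'(1)$, which gives the bound for $G'-eG$.
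\end{proof}

\begin{proposition}[criterion for sheet points]\label{sheet}
There are $\eps_1>0$ and $R_1<\infty$, depending on $\delta_0$, with the following property. Let $M_{-1}$ be an $\eps_1$-tube over $\BB_{2R}$, where $R\ge R_1$. Let $G=G^J$ with $J=\lfloor R^{1/4}\rfloor$, and suppose that
\[
|G-G(0)|\le\tfrac1{100}|G(0)|\quad\text{on }\BB_R,\qquad |G(0)|\ge e^{-R^{1/5}}.
\]
Then every point of the time zero slice over $y=0$ is a sheet point.
\end{proposition}
\begin{proof}
Choose $\eps_2$ small, then $\eps_1\ll\eps_2$, and then $R_1$ large. Put $\hat R_i=e^{i/4}R$. Let $\bar U_i,G_i$ be formed at scale $e^{-i/2}$ with $\lfloor\hat R_i^{1/4}\rfloor$ iterations, and let $\lambda_i=G_i(0)\in\R$. We claim that up to and including the first $i$ with $|\lambda_i|\ge\eps_2$,
\begin{equation}\label{ind}
|G_i-\lambda_i|\le\tfrac1{100}|\lambda_i|\quad\text{and}\quad[\bar U_i]\le\tfrac1{100}\eps_2\qquad\text{on }D(\hat R_i),
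\end{equation}
and that $2|\lambda_{i-1}|\le|\lambda_i|\le3|\lambda_{i-1}|$.

Suppose this holds at step $i$, with $|\lambda_i|<\eps_2$. Then we have a $2\eps_2$-tube, and the right side of \eqref{key} is at most $\eta|\lambda_i|$, where $\eta=C(\eps_2+J^{-2})$. In the variables of step $i$, the next domain is $D(e^{-1/4}\hat R_i)$. By Montel's theorem and the maximum principle, restriction to this domain reduces $\sup|G_i-\lambda_i|$ by a dimensional factor less than $1$. For small $\eta$, this gives the first part of \eqref{ind} at step $i+1$, and also the growth of $\lambda_i$. The second part follows from
\[
[\bar U_{i+1}]\le C\eps_1+\eta\sum_{l\le i}|\lambda_l|\le C\eps_1+2\eta\eps_2 .
\]

At the last step, $\lambda=\lambda_i$ satisfies $\eps_2\le|\lambda|\le3\eps_2$, and $|U-(0,\lambda)|\le|\lambda|/50$ on $D(\hat R_i)$. As $R\to\infty$, Cauchy's estimates show that at this scale the hypersurface subconverges, after translation in $z$, to an isometric copy of $\R^2\times\Sigma_0$. The cross-section $\Sigma_0$ is $C\eps_2$-close in $C^{2,\alpha}$ to a round sphere, and it lies between spheres of radii $\sqrt{2m}+\lambda\pm|\lambda|/10$.

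If $\lambda<0$, the product flow vanishes a definite time before $0$. For large $R$ there is then no point over $y=0$ at time zero. If $\lambda>0$, the product flow is smooth for a definite time after $0$. By the stability of round spheres \cite{Hui84,GaH}, its time zero slice is $\delta_0/2$-close to $\mathcal C^2$ after translation and scaling, provided $\eps_2$ is small. The flows converge smoothly by \cite{Whi05}, which proves the assertion.
\end{proof}

\section{Fine bubble-sheet analysis}\label{fine}
Put $\mu=1/(4m)$, and let $\beta>0$ be a small dimensional constant, fixed in the proof below. Choose $\nu_*>0$ small, depending on $\delta_0$, and then $\delta\ll\nu_*$.

By Theorem \ref{tilt} there are $\delta',r_0>0$ with the following property. Put $r_j=e^{-j/2}r_0$. For a regular point $X\in\M$ near $X_*$, let $j_X<\infty$ be the largest $j$ such that $X$ is $(2,\delta')$-cylindrical at scale $r_j$. Then $X$ is $(2,\delta)$-cylindrical, with the axis of $F_*$, at all scales between $r_{j_X}$ and $r_0/\delta$. We take $r_0/\delta$ much smaller than $\mathcal V$.

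\begin{proposition}[unstable and neutral modes]\label{modes}
For $0\le j\le j_X$ there are frames $F_j$ and polynomials
\[
q_j(\xi)=a_j+b_j\cdot\xi+\A_j\xi\cdot\xi-2\tr\A_j\qquad(\A_j\text{ symmetric})
\]
with the following properties. Let $|q_j|$ be the Euclidean norm of $(a_j,b_j,\A_j)$, and put
\[
\nu_0=\nu_*,\qquad \nu_j=\max\{e^{-\mu}\nu_{j-1},|q_j|\},\qquad K_j=\nu_j^{-\beta}.
\]
Then $|q_j|\le\nu_j\le\nu_*$, and:
\begin{enumerate}[(a)]
\item In every frame $F$ with $|F-F_j|\le\nu_j^{3/2}$, the flow at scale $r_j$ around $X$ is a $\nu_j^{0.98}$-tube over $\BB_{K_j^2}$, and $|U-(0,q_j)|\le\nu_j^{1.4}$ there.
\item For $j<j_X$ we have $|F_{j+1}-F_j|\le C\nu_j^{1.8}$ and
\[
(a_{j+1},b_{j+1},\A_{j+1})=(ea_j,e^{1/2}b_j,\A_j)+O(\nu_j^{1.9}).
\]
\item If $j<j_X$ and $|a_j|+|b_j|\le\nu_j^{1.2}$, then $\A_{j+1}=\A_j-c_0\A_j^2+O(\nu_j^{2.1})$, where $c_0=4/\sqrt{2m}$.
\item $\nu_{j_X}\ge c(\delta')>0$.
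\end{enumerate}
\end{proposition}
\begin{proof}
The function $\phi(\xi,\theta,\sigma)=e^{\sigma/2}P(e^{-\sigma/2}\xi,\theta,-e^{-\sigma})-\sqrt{2m}$ satisfies
\[
\phi_\sigma=\mathcal L\phi+Q,\qquad \mathcal L=\Delta_\xi-\tfrac12\xi\cdot\nabla_\xi+L .
\]
The operator $\mathcal L$ is selfadjoint for the weight $e^{-|\xi|^2/4}$. Its eigenfunctions with nonnegative eigenvalue span the polynomials $q$, the \emph{translations} $\theta_a$ and the \emph{tilts} $\xi_i\theta_a$. The rest of the spectrum lies in $(-\infty,-2\mu]$. We always remove the translations by adding a constant first harmonic to $P$, which affects neither $U$ nor \eqref{P}. Spectral projections are taken after cutting off at a radius comparable to $K_j$. The resulting errors are $O(\nu_j^{10})$ and will be suppressed.

We construct $F_j$ inductively, so that its $y$-plane is within angle $\nu_*$ of that of $F_*$, and so that at scale $r_j$
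\begin{equation}\label{hyp}
\phi(0)=q_j+(\text{a tilt of norm}\le\nu_j^{1.8})+(\text{a stable part of norm}\le\nu_j^{3/2}).
\end{equation}
For $j=0$ take $F_0=F_*$. Assume that the construction has been carried out up to $j$, and write $\nu=\nu_j$.

\emph{Step 1: proof of (a).} For $0\le i\le j$ we have $\nu_i\le e^{\mu(j-i)}\nu$, and hence $|F-F_i|\le Ce^{2\mu(j-i)}\nu$. Cylindricality gives uniform bounds for derivatives of high order on fixed real discs. Interpolating these with \eqref{hyp}, we find that in the frame $F$, at scale $r_i$, on the real unit disc,
\[
|U|\le\omega_i:=C\min\{\nu_*,e^{2\mu(j-i)}\nu\}^{1/2}.
\]
Since $\nu\ge e^{-\mu j}\nu_*$, this also holds for negative $i$ with $\sqrt2r_i\le r_0/\delta$.

Put $\hat R_i=\max\{R_*,e^{-(j-i)/4}\nu^{-\beta_1}\}$, with $R_*$ large and $\beta_1\le\frac14$ small, both dimensional. We claim that at scale $r_i$ the flow is an $\eps_0$-tube over $D(\hat R_i)$. At the most negative index we have $\hat R_i=R_*$, and the claim follows from Lemma \ref{hol}(b). If it holds for $i-1$, then Lemma \ref{hol}(a) gives an $\eps'$-tube over $D(e^{1/8}\hat R_i)$ at scale $r_i$. Lemma \ref{small}(b) yields $|U|\le\omega_i^{c/\log\hat R_i}$ on $D(\hat R_i)$, and this is at most $\eps_0$ when $\beta_1$ and $\nu_*$ are small.

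Thus at scale $r_j$ we have an $\eps_0$-tube over $D(\nu^{-\beta_1})$. On the real unit disc, \eqref{hyp} and interpolation give $|U-(0,q_j)|\le C\nu^{1.49}$. With $\beta=\beta_1/200$, Lemma \ref{small}(a) proves (a).

\emph{Step 2: the next scale.} By Proposition \ref{step}, $[U]_{[0,1]}\le C\nu^{0.98}$ on $D(K_j^2/2)$. Hence $|Q|\le C\nu^{1.96}$, and in the weighted norm
\begin{equation}\label{duh}
\phi(\sigma)=e^{\sigma\mathcal L}\phi(0)+O(\nu^{1.9})\qquad(0\le\sigma\le1).
\end{equation}
An infinitesimal rotation in the $(y_i,z_a)$-plane changes $P$ by $\pm(y_i\theta_a+z_aP_i)$. So a rotation through an angle $O(\nu^{1.8})$ cancels the tilt in $\phi(1)$, while making further changes of size $O(\nu^{2.7})$. This defines $F_{j+1}$ and $q_{j+1}$, and proves (b). The new stable part has norm at most $e^{-2\mu}\nu^{3/2}+C\nu^{1.9}\le\nu_{j+1}^{3/2}$, so \eqref{hyp} persists.

Let $\vartheta$ be the angle between the $y$-planes of $F_{j+1}$ and $F_*$. By cylindricality, on $|\xi|\le2$ the new function $\phi$ is a tilt of size comparable to $\vartheta$, plus $O(\vartheta^2+\delta)$. Tilts are orthogonal to functions of $\xi$. Comparing with \eqref{hyp}, we get $\vartheta+|q_{j+1}|\le C(\delta+\nu_*^{3/2})\le\nu_*$. This closes the induction.

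\emph{Step 3: proof of (c).} Let $q=\A_j\xi\cdot\xi-2\tr\A_j$. By \eqref{duh}, $\phi(\sigma)=q+O(\nu^{1.2})$ in the weighted norm. As in Step 1, this gives $|U-(0,q)|\le\nu^{1.15}$ for $\xi\in\BB_{K_j^2}$ and $0\le\sigma\le1$. By \eqref{quad},
\[
Q=-\frac{q^2}{2\sqrt{2m}}+O(\nu^{2.1}).
\]
Diagonalize $\A_j$ and use $(\xi^2-2)^2=(\xi^4-12\xi^2+12)+8(\xi^2-2)+8$. This shows that the neutral part of $q^2$ has matrix $8\A_j^2$. Projecting the equation for $\phi$ gives (c).

\emph{Step 4: proof of (d).} Suppose $\nu_{j_X}$ is very small. By (a), at scale $r_{j_X}$ the flow is very close to a translate of a cylinder on a very large ball. Since $X\in\M$, pseudolocality and avoidance force the axis to pass very close to the origin. Then $X$ is $(2,\delta')$-cylindrical at scale $r_{j_X+1}$, contrary to the definition of $j_X$.
\end{proof}

Put $\rho_j=K_jr_j$. Since $e^{-\mu}\le\nu_{j+1}/\nu_j\le3$, we have
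\begin{equation}\label{gamma}
\gamma_j:=\rho_{j+1}/\rho_j\in[e^{-1},e^{-1/4}].
\end{equation}
Let $j_1=j_1(X)\le j_X$ be maximal such that $\nu_j=\nu_*e^{-\mu j}$ for all $j\le j_1$. We call $[0,j_1]$ the \emph{decay range}. By (b), $\nu_j=|q_j|$ for all $j>j_1$.

\section{Unique continuation and doubling}\label{uc}
In the decay range the polynomials $q_j$ may carry no information, and we use the defect instead. We work in the single frame $F_{j_1}$, to which Proposition \ref{modes}(a) applies for all $j\le j_1$. In this section $\nu_j=\nu_*e^{-\mu j}$, so $K_j$ grows geometrically and $\gamma_j=\gamma=e^{\beta\mu-1/2}$. Let $\bar U_j,G_j$ be formed at scale $r_j$ with $J_j=\lfloor K_j^{1/4}\rfloor$ iterations, and put
\[
f_j(\xi)=G_j(K_j\xi),\qquad \Phi_j(u)=\sup_{\BB_u}|f_j| .
\]

\begin{proposition}[dichotomy]\label{dich}
At least one of the following holds.
\begin{enumerate}[(i)]
\item In a neighborhood of $X_*$, all points of $\M$ at regular times are sheet points.
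\item There are $j_0,N<\infty$ such that, for all regular $X\in\M$ near $X_*$ and $j_0\le j\le j_1(X)$,
\[
\Phi_j(1.1)\le1.1^N\Phi_j(1),\qquad \Phi_j(1)\ge e^{-Nj},
\]
and, if $j<j_1(X)$, also $\sup_{\BB_1}|f_{j+1}-ef_j(\gamma\,\cdot)|\le CK_j^{-1/2}\Phi_j(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $j_1$ is bounded near $X_*$, then (ii) is vacuously true. Otherwise, consider any sequence $X_i\to X_*$ with $j_1(X_i)\to\infty$. By Montel's theorem, in any limit frame the flow at scale $r_j$ around $X_*$ is a $\nu_j^{0.98}$-tube over $\BB_{K_j^2}$, for every $j$. The limit frame therefore has the same $y$-plane as $F_*$. Up to elements of $O(2)$, the functions $f_j$ of the points $X_i$ converge to the functions $f_j^*$ of $X_*$ in the frame $F_*$.

\emph{Case 1: $\sup_{\BB_1}|f_j^*|>\exp(-K_j^{1/10})$ for arbitrarily large $j$.} Fix a large index $j'$ of this kind. For some $j_0\ge j'$, the same inequality holds at $j'$ for every $X$ near $X_*$ with $j_1(X)\ge j_0$. Fix such an $X$, and put
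\[
N_j=\frac{\log(\Phi_j(1.1)/\Phi_j(1))}{\log1.1},\qquad N=11K_{j'}^{1/10}+1 .
\]
Since $\Phi_{j'}(1.1)\le1$, we have $N_{j'}\le N-1$. Suppose inductively that $N_j\le N$ and $\Phi_j(1)\ge e^{-N(j-j'+1)}$, where $j'\le j<j_1$. By the three circles theorem, $\Phi_j(u')\le(u'/u)^N\Phi_j(u)$ for $u\le u'\le1$.

Let $u\in\{\gamma,1.1\gamma\}$. We have $J_j^2/K_j\le K_j^{-1/2}$ and $N\le12K_j^{1/10}$. Hence on $\BB_{uK_j}$,
\[
G_j^*\le\max_{l\le3J_j}2^{-l}\big(1+2lK_j^{-1/2}\big)^N\Phi_j(u)\le\Phi_j(u).
\]
Because $J_j$ grows geometrically and $j'$ is large, we also have
\[
4^{-J_j}\le K_j^{-1/2}e^{-N(j-j'+2)}\le K_j^{-1/2}\Phi_j(u).
\]
So \eqref{key} gives
\[
\sup_{\BB_{u/\gamma}}|f_{j+1}-ef_j(\gamma\,\cdot)|\le CK_j^{-1/2}\Phi_j(u).
\]
It follows that $\Phi_{j+1}(1)\ge\Phi_j(\gamma)\ge e^{-N}\Phi_j(1)$. Using the three circles theorem again, it also follows that $N_{j+1}\le N_j+CK_j^{-1/2}$. These increments sum to less than $1$ when $j'$ is large. The induction continues up to $j_1$, which proves (ii).

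\emph{Case 2: $\sup_{\BB_1}|f_j^*|\le\exp(-K_j^{1/10})$ for all large $j$.} We now work around $X_*$. Let $j'$ be large, and put
\[
s_j=K_j^{-1/(20p_0)},\qquad \hat R_{j'}=K_{j'}^2/2,\qquad \hat R_{j+1}=e^{1/2}(1-s_j)\hat R_j .
\]
Then $\hat R_j\ge K_j^2/2$ and $\log\hat R_j\le C\log K_j$. Since $\sum s_j<\infty$, the unscaled radii $r_j\hat R_j$ decrease to a \emph{positive} limit.

We claim that for all $j\ge j'$, the functions $G_j,\bar U_j$ extend to $D(\hat R_j)$ with $|G_j|+[\bar U_j]\le CK_{j'}^{-1}$. This holds for $j=j'$ by \eqref{picard}. If it holds for $j$, then Lemma \ref{small}(b) gives
\[
|G_j|\le\exp\big(-cK_j^{1/20}/\log K_j\big)\le K_j^{-1}\qquad\text{on }D((1-s_j/2)\hat R_j).
\]
Since $s_j\hat R_j\gg J_j^3$, Proposition \ref{step} applies on $D((1-s_j)\hat R_j)$. There it bounds both $|G_{j+1}|$ and the change from $\bar U_j$ to $\bar U_{j+1}$ by $CK_j^{-1}$. Summing this geometric series proves the claim.

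Thus over a fixed disc, at all times shortly before $t_*$, the flow is a $CK_{j'}^{-1}$-tube at scale $\sqrt{t_*-t}$. For large $j'$, all its points near $p$ are sheet points. The area near $p$ tends to zero as $t\nearrow t_*$, so by the monotonicity formula the flow is empty near $p$ just after $t_*$. The time $t_*$ itself is not regular. This proves (i).
\end{proof}

\section{The length of the edge}\label{edge}
For a holomorphic function $f$, let $\|f\|$ be its norm in $L^2(\partial\BB_1)$, and put $\hat f=f/\|f\|$. Homogeneous polynomials of different degrees are orthogonal for this norm.

\begin{lemma}[finitely many profiles]\label{prof}
Let $f_j$, for $j$ in an interval, be nonzero holomorphic functions on $\BB_{1.1}$. Suppose that
\[
\sup_{\BB_{1.1}}|f_j|\le\Lambda\|f_j\|,\qquad\|f_{j+1}-ef_j(\gamma_j\,\cdot)\|\le\eta_j\|f_j\|,\qquad\sum\eta_j\le\Lambda,
\]
with $\gamma_j$ as in \eqref{gamma}. Then there is $d_0=d_0(\Lambda)$ such that, for every $\varsigma>0$, the interval splits into at most $C(\Lambda,\varsigma)$ subintervals of the following two kinds: single indices, and intervals on which $\hat f_j$ stays within $\varsigma$ of one homogeneous polynomial of norm one and degree at most $d_0$.
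\end{lemma}
\begin{proof}
Constants here depend on $\Lambda$. Split $f_j=f_j^{\le d}+f_j^{>d}$ by degree, and define $\vartheta_j^d\in[0,\pi/2]$ by $\tan\vartheta_j^d=\|f_j^{\le d}\|/\|f_j^{>d}\|$. The first hypothesis gives $d_0$ with $\vartheta_j^{d_0}\ge\pi/4$ for all $j$. In particular $\|f_j(\gamma_j\,\cdot)\|\ge c\|f_j\|$.

Dilation by $\gamma_j$ multiplies $\tan\vartheta_j^d$ by at least $e^{1/4}$. Therefore
\[
\vartheta_{j+1}^d\ge\vartheta_j^d+c\sin2\vartheta_j^d-C\eta_j .
\]
Hence the numbers $\omega_j=\sum_{d\le d_0}\sin2\vartheta_j^d$ satisfy $\sum_j\omega_j\le C$. By considering the least $d$ with $\vartheta_j^d\ge\pi/4$, we see that $\hat f_j$ is within $C\omega_j$ of a homogeneous polynomial of norm one and degree at most $d_0$. Consequently $\|\hat f_{j+1}-\hat f_j\|\le C(\omega_j+\eta_j)$. Cut the interval at each index where $\omega_j$ exceeds $c\varsigma$, and whenever the accumulated variation of $\hat f_j$ exceeds $c\varsigma$.
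\end{proof}

In the rest of this section, $t<T$ is a regular time. Near a $2$-cylindrical point we put $E=E_t$. Near any other point of $\M$ we put $E=M_t$.

\begin{definition}[short and transversal intervals]
Let $\Lambda\ge1$. An interval $[a',a]$ is \emph{short} if $a\le\Lambda a'$. It is \emph{transversal at $x\in E$} if there is a unit vector $w\in\R^{n+1}$ such that
\[
|w\cdot(x'-x)|\ge|x'-x|/\Lambda\qquad\text{for all }x'\in E\text{ with }a'\le|x'-x|\le a .
\]
\end{definition}

\begin{proposition}[cone condition]\label{cone}
Let $X_*$ be $k$-cylindrical, with $k\le2$. There is $\Lambda<\infty$ such that, for all $X=(x,t)$ near $X_*$ with $x\in E$, the interval $[\rr(x),1]$ is covered by at most $\Lambda$ intervals, each of which is short or transversal at $x$.
\end{proposition}
\begin{proof}
Suppose first that $k=2$. We may assume that alternative (ii) of Proposition \ref{dich} holds. For $j\le j_1$ we use the frame $F_{j_1}$ and the functions $f_j$ of Section \ref{uc}. For $j_1<j\le j_X$ we use the frame $F_j$ and put $f_j(\xi)=q_j(K_j\xi)$. In the latter range $\|f_j\|\ge c\nu_j$. Moreover, by Proposition \ref{modes}(a) and \eqref{picard}, the defect satisfies $G_j(K_j\,\cdot)=f_j+O(\nu_j^{1.4})$ on $\BB_1$.

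\smallskip
\textbf{Claim.} Given $d_0$ and $c_1>0$, there are $\varsigma,\vartheta_0>0$ with the following property. Suppose $\hat f_j$ is within $\varsigma$ of a homogeneous polynomial $H$ of norm one and degree at most $d_0$. Suppose also that $|H(\mathbf e)|\ge c_1$ for a real unit vector $\mathbf e$, and that $K_j$ is large in terms of $d_0,c_1,\delta_0$ (and of $j_0,N$ if $j\le j_1$). Let $\mathbf e^\perp$ be a unit vector in the $y$-plane orthogonal to $\mathbf e$. Then
\[
|\mathbf e^\perp\cdot(x'-x)|\ge\tfrac14\vartheta_0|x'-x|\qquad\text{for all }x'\in E_t\text{ with }\rho_j/20\le|x'-x|\le\rho_j/5 .
\]

To prove the claim, write $x'-x=(y',z')$. By Proposition \ref{modes}(a) and avoidance, $|z'|\le\rho_j/100$. So $\xi'=y'/\rho_j$ has norm between $\frac1{25}$ and $\frac15$. Suppose $\xi'$ makes an angle less than $\vartheta_0$ with $\pm\mathbf e$. If $\vartheta_0$ and $\varsigma$ are small, then on $\BB_{\vartheta_0}(\xi')$ the function $G_j(K_j\,\cdot)$ differs from its central value by at most $\frac1{300}$ of that value.

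The modulus of the central value is at least a constant times $e^{-Nj}$, or a constant times $\nu_j$. In either case it is bounded below by a fixed negative power of $K_j$. We can therefore apply Proposition \ref{sheet}, centered at $K_j\xi'$, with $R=\vartheta_0K_j$. The change in the number of iterations is harmless by \eqref{picard}. We conclude that $x'$ is a sheet point, which is a contradiction. This proves the claim.

\smallskip
By \eqref{gamma}, consecutive intervals $[\rho_j/20,\rho_j/5]$ overlap. A run of indices to which the claim applies with the same $\mathbf e$ therefore gives one transversal interval. We split $[0,j_X]$ into three ranges.

\emph{The decay range.} For $j_0\le j\le j_1$, Proposition \ref{dich}(ii) and the three circles theorem give
\[
\sup_{\BB_{1.1}}|f_j|\le C(N)\Phi_j(\tfrac12)\le C(N)\|f_j\| .
\]
So Lemma \ref{prof} applies with $\eta_j=C(N)K_j^{-1/2}$. Every homogeneous $H$ of norm one and degree at most $d_0$ satisfies $|H(\mathbf e)|\ge c(d_0)$ for some real unit vector $\mathbf e$. Thus, apart from boundedly many indices, the decay range consists of boundedly many runs.

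\emph{The neutral range.} Let $j_2\in[j_1,j_X]$ be maximal such that $u_j:=|a_j|+|b_j|\le|\A_j|^{1.2}$ for $j_1<j\le j_2$. In this range $\nu_j$ is comparable to $|\A_j|$, and $\hat f_j$ is within $CK_j^{-2}$ of a multiple of $\A_j\xi\cdot\xi$. Write $\A_j=\tau_jI+\mathring\A_j$, with eigenvalues $\tau_j\pm w_j$ and $w_j\ge0$. Proposition \ref{modes}(c) gives
\[
\tau_{j+1}=\tau_j-c_0(\tau_j^2+w_j^2)+O(\nu_j^{2.1}),\qquad \mathring\A_{j+1}=(1-2c_0\tau_j)\mathring\A_j+O(\nu_j^{2.1}).
\]
In particular $\tau_j-\tau_{j+1}\ge c\nu_j^2$, and $|\tau|\le C\nu_j$ on $[\tau_{j+1},\tau_j]$. Hence
\begin{equation}\label{sum}
\sum_{j_1<j\le j_2}\nu_j^{1.1}\le C\int_{|\tau|\le C\nu_*}|\tau|^{-0.9}\,d\tau\le C\nu_*^{0.1}.
\end{equation}
When $w_j/|\tau_j|\in[\frac14,\frac34]$, one step multiplies this ratio by $1-c_0\tau_j(1-w_j^2/\tau_j^2)+O(\nu_j^{1.1})$. So the ratio crosses $\frac12$ at most once while $\tau_j>0$, and at most once while $\tau_j<0$. The range thus splits into at most four intervals, on each of which $\tau_j$ and $w_j-|\tau_j|/2$ do not change sign.

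On an interval where $w_j\le|\tau_j|/2$, every real unit vector satisfies $|\A_j\mathbf e\cdot\mathbf e|\ge c|\A_j|$. On the other intervals, $\mathring\A_j/w_j$ changes by $O(\nu_j^{1.1})$ in each step, so it is nearly constant by \eqref{sum}. There we take for $\mathbf e$ an eigenvector of the first matrix $\mathring\A_j$ whose eigenvalue has the sign of $\tau_j$, and again $|\A_j\mathbf e\cdot\mathbf e|\ge c|\A_j|$ throughout. The claim applies with dimensional constants. By \eqref{sum} the frames vary by at most $C\nu_*^{0.1}\ll\vartheta_0$, so each of these intervals gives a transversal interval.

\emph{The growth range.} If $u_j>|\A_j|^{1.2}$, then $\nu_j^{1.9}\le Cu_j^{1.5}$. Proposition \ref{modes}(b) then gives $u_{j+1}\ge1.6u_j$ and $|\A_{j+1}|^{1.2}\le1.1u_j$. So for $j_2<j\le j_X$, the numbers $u_j$ grow geometrically and $\nu_j\le Cu_j^{5/6}$. Hence $\sum K_j^{-2}$ and the total variation of the frames are as small as we like when $\nu_*$ is small. Proposition \ref{modes}(b) also shows that
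\[
\|f_{j+1}-ef_j(\gamma_j\,\cdot)\|\le CK_j^{-2}\|f_j\| .
\]
Lemma \ref{prof} and the claim therefore apply with dimensional constants.

\smallskip
We have covered $[\rho_{j_X},1]$. The interval $[r_{j_X},\rho_{j_X}]$ is short by Proposition \ref{modes}(d). It remains to treat the scales $r_j$ with $j>j_X$. The following argument also handles the case $k\le1$, in which we put $r_0=1$ and $j_X=0$.

Apply Lemma \ref{few} with a small parameter, less than $\delta'$ if $k=2$. At all but boundedly many of the remaining scales, the model is a hyperplane, $\mathcal C^1$ or $\mathcal C^0$. If it is a hyperplane, then $r_j\le\rr(x)$ by pseudolocality. Also by pseudolocality, consecutive good scales have the same model. Along a run of necks, Theorem \ref{tilt} provides one axis. By avoidance, $M_t\cap B(x,100Cr_j)$ lies within $Cr_j$ of this axis, so its direction $w$ gives transversality on $[10Cr_j,100Cr_j]$. Along a run of spheres, $M_t$ has no points at these distances from $x$. The remaining gaps are short.
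\end{proof}

\begin{lemma}[covering]\label{cover}
Let $\mathcal F\subset E$ be a finite set with at least two points and diameter at most $\varrho$, such that the balls $B(x,\rr(x)/10)$, $x\in\mathcal F$, are disjoint. Suppose that for each $x\in\mathcal F$ the interval $[\rr(x),\varrho)$ is covered by at most $l$ short or transversal intervals. Then $\sum_{x\in\mathcal F}\rr(x)\le C(n,\Lambda,l)\varrho$.
\end{lemma}
\begin{proof}
Disjointness gives $\rr\le10\varrho$, and shows that only boundedly many points have $\rr\ge\varrho$. This settles the case $l=0$, and we proceed by induction on $l$. For each remaining $x$, choose $a(x)\in[\rr(x),\varrho]$ such that $[a(x),\varrho]$ is short or transversal and $[\rr(x),a(x))$ is covered by $l-1$ intervals.

Divide these points into boundedly many classes. In one class $[a(x),\varrho]$ is short. In each of the others it is transversal, with constant $2\Lambda$ and a common vector $w$ taken from a finite net. Fix a class $\mathcal F'$, and put
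\[
s(x)=\min_{x'\in\mathcal F'}\big(a(x')+|x-x'|\big).
\]
This function is $1$-Lipschitz, and $\rr(x)/10\le s(x)\le a(x)$ on $\mathcal F'$. Choose $x_i\in\mathcal F'$, with $s_i=s(x_i)$, such that the balls $B(x_i,s_i/20)$ are disjoint and the balls $B(x_i,s_i/4)$ cover $\mathcal F'$. On $\mathcal F'\cap B(x_i,s_i/4)$ we have $a\ge s_i/2$. The sum of $\rr$ over this set is therefore at most $Cs_i$, by the induction hypothesis, or trivially if the set is a single point.

It remains to show that $\sum s_i\le C\varrho$. In the short class $s_i\ge\varrho/\Lambda$, so there are boundedly many $x_i$. In a transversal class, let $I_i\subset\R$ be the interval with center $w\cdot x_i$ and radius $s_i/(200\Lambda)$. Suppose that $I_i$ meets $I_j$, where $i\neq j$ and $s_i\le s_j$. Since $|x_i-x_j|\ge s_j/20$, we get
\[
|w\cdot(x_i-x_j)|\le|x_i-x_j|/(5\Lambda).
\]
Choose $x'\in\mathcal F'$ with $a(x')+|x_i-x'|=s_i$. If $|x_i-x_j|\ge100\Lambda s_i$, then transversality at $x'$ gives
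\[
|w\cdot(x_i-x_j)|\ge|x_i-x_j|/(2\Lambda)-2s_i,
\]
which contradicts the previous inequality. So $|x_i-x_j|\le100\Lambda s_i$. By disjointness, only boundedly many $j$ are possible for each $i$. The intervals $I_i$ thus have bounded overlap. They lie in an interval of length $2\varrho$, which completes the proof.
\end{proof}

\begin{theorem}[length of the edge]\label{length}
Every point $X_*\in\M$ with $t_*\le T$ has a space-time neighborhood $\mathcal U$ and a constant $C<\infty$ with the following property. For every regular time $t<T$, the part of $E$ in $\mathcal U$ is covered by balls $B(x_i,\rr(x_i)/2)$ with $x_i\in M_t$ and $\sum\rr(x_i)\le C$.
\end{theorem}
\begin{proof}
By Vitali's lemma, it suffices to bound $\sum\rr(x_i)$ when the balls $B(x_i,\rr(x_i)/10)$ are disjoint. Near a regular point, $\rr$ is bounded below. Near a cylindrical point, apply Proposition \ref{cone} and Lemma \ref{cover}.

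At a conical or compact singularity $(p,T)$, the tangent flow is unique by \cite{CS,Sch}. Smooth convergence to the shrinker shows that $\rr(x)$ is comparable to $\sqrt{T-t}$ when $|x-p|\le C\sqrt{T-t}$. When $|x-p|$ is larger, apply pseudolocality on the nearly flat end of the shrinker, at a scale that is a small multiple of $|x-p|$. Together with the Lipschitz property of $\rr$, this shows that $\rr(x)$ is comparable to $|x-p|+\sqrt{T-t}$ near $(p,T)$. Each dyadic value of this quantity then accounts for boundedly many balls, and the sum is geometric.
\end{proof}

\section{Completion of the proof}\label{completion}
The part of $\M$ with $t\le T$ is compact. It is therefore enough to prove both theorems locally, near each of its points $X_*=(p,t_*)$. Constants may now depend on $\M$ and $X_*$, but not on $t$.

\begin{proof}[Proof of Theorem \ref{cb}]
The area ratios of $M_t$ are bounded, by the monotonicity formula. So the integral of $|A|^{n-1}$ over $M_t\cap B(x,\rr(x)/2)$ is at most $C\rr(x)$. Sum over the balls of Theorem \ref{length}.
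\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma:[0,L]\to M_t$ be a minimizing geodesic parametrized by arclength, and let $f=d_t(\gamma(0),\cdot)$, so that $f(\gamma(s))=s$. We must bound the length of the part of $\gamma$ in a fixed neighborhood of $X_*$. Each set $M_t\cap B(x,\rr(x)/2)$ has intrinsic diameter at most $2\rr(x)$. Hence Theorem \ref{length} gives the bound unless $X_*$ is $2$-cylindrical, which we now assume.

Let $\pi$ be the projection to the $y$-plane of $F_*$, and let $\mathbb D$ be a small closed disc centered at $\pi(p)$. For $t$ near $t_*$, let $\Sigma$ be the part of $\mathcal V\cap\pi^{-1}(\mathbb D)$ in the component of $M_t$ containing $\gamma$. By Lemma \ref{conf}, $\Sigma$ is compact and lies in $\mathcal U$, and $\gamma$ can leave $\Sigma$ only over $\partial\mathbb D$. The confining region in that lemma contains no large flat $n$-disc, so $\rr(x)\le C(|x-p|+|t-t_*|^{1/2})$ on $\Sigma$.

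Let $x\in\Sigma$ be a sheet point of radius $\rho$. Then $\rho$ is small, so Lemma \ref{conf} applies at $(\hat x,t+\rho^2/2m)$. It shows that over the disc $B(\pi(x),10\rho)$, all of $M_t\cap\mathcal V$ is a single nearly cylindrical piece. On this piece $\rr$ is comparable to $\rho$, intrinsic distances are at most $C\rho$, and $\pi$ is a fibration whose fibers are connected spheres.

Let $\Gamma\subset\mathbb D$ be the union of $\partial\mathbb D$ with a diameter through each of the points $\pi(\gamma(0))$ and $\pi(\gamma(L))$ that lies in $\mathbb D$. This set is connected and has bounded length. Put
\[
E'=\Sigma\cap\big(E_t\cup\pi^{-1}(\Gamma)\big).
\]
Apply Vitali's lemma to the discs $B(\pi(x),\rho)$ of the sheet points over $\Gamma$. Each such disc contains a part of $\Gamma$ of length at least $c\rho$. Combining this with Theorem \ref{length}, we find points $x_i$ with $\sum\rr(x_i)\le C$, such that every $x\in E'$ satisfies $d_t(x,x_i)+\rr(x)\le C\rr(x_i)$ for some $i$. Hence, outside a set of values $s$ of measure at most $C$, the function
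\[
\varphi=(f-s)/\rr
\]
satisfies $|\varphi|>2$ on $E'$. We finish the proof by showing that $\gamma(s)\notin\Sigma$ for every such $s$.

Define
\[
\Omega=\pi\big(\Sigma\cap\{|\varphi|<2\}\big),\qquad \Omega'=\pi\big(\Sigma\cap\{|\varphi|\le1\}\big).
\]
Every point of $\Sigma$ with $|\varphi|<2$ is a sheet point that does not lie over $\Gamma$. So $\Omega$ is open and disjoint from $\Gamma$, and $\Sigma$ is a sphere bundle over $\Omega$. The set $\Omega'$ is a compact subset of $\Omega$. For $y\in\Omega$, let $u(y)$ be the minimum of $\varphi$ on the fiber over $y$, truncated to take values in $[0,1]$. The fibers are connected, so over $\Omega\setminus\Omega'$ we have $u\circ\pi=\mathbf 1_{\{\varphi>0\}}$.

We therefore obtain two continuous maps. The first is $w:\Sigma\to\R$, equal to $u\circ\pi$ over $\Omega$ and to $\mathbf 1_{\{\varphi>0\}}$ elsewhere. The second is $g:\mathbb D\to\R/\mathbb Z$, equal to $u$ modulo $1$ on $\Omega$ and to $0$ elsewhere. Since $\mathbb D$ is simply connected and $\Gamma$ is connected, $g$ has a real lift $\tilde g$ that vanishes on $\Gamma$. The function $w-\tilde g\circ\pi$ is continuous and integer valued on $\Sigma$.

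Suppose that $\gamma(s)\in\Sigma$. Let $[s_-,s_+]$ be the maximal interval containing $s$ on which $\gamma$ stays in $\Sigma$. Both $\gamma(s_\pm)$ lie over $\Gamma$, so $s_-<s<s_+$. Hence $w-\tilde g\circ\pi$ equals $0$ at $\gamma(s_-)$ and $1$ at $\gamma(s_+)$. But it is constant along $\gamma|_{[s_-,s_+]}$. This contradiction completes the proof.
\end{proof}

\end{document}
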